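\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}

\newcommand{\T}{\mathbf T}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathrm C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\toD}{\stackrel{\mathrm D}{\rightarrow}}

\title{Brownian motion generated by irrational rotations\\ and flat mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a particle moving in a periodic array of flat rectangular mirrors in $\R^3$.
This billiard has zero entropy and zero Lyapunov exponents, and the velocity takes only eight values.
For almost every array in a finite dimensional family, and for almost every direction, we show that the
diffusively rescaled trajectory converges to a non degenerate three dimensional Brownian motion.
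The array and the direction are fixed, and only the initial position is random.
Each coordinate of the motion is an ergodic sum of a step function over a two-point extension of a rotation of $\T^2$,
and we prove the invariance principle for these sums.
The Gaussian law is derived from moments of order four and from the rigidity times of the rotation.
\end{abstract}

\section{Introduction}

Does a particle need chaos in order to diffuse? In the periodic Lorentz gas with finite horizon, convergence to
Brownian motion is a consequence of the hyperbolicity created by the curvature of the scatterers \cite{bun}.
When the scatterers have flat sides, the Lyapunov exponents vanish. Simulations nevertheless show normal diffusion
in many such models \cite{det}\cite{san}; see Section 6.4 of \cite{det2} for a survey.
The available theorems describe other regimes. The periodic wind-tree model in the plane spreads with exponent $2/3$ \cite{del},
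and Brownian or Markov limits have been obtained for scatterers whose size tends to zero \cite{lut}\cite{mar}.
We know of no fixed periodic billiard with flat walls for which normal diffusion has been proved.
This paper provides such billiards.

Our billiards are driven by irrational rotations. Over a rotation of the circle, central limit theorems hold for
specially constructed irregular functions \cite{bur}\cite{lac}. For step functions, the Denjoy-Koksma inequality forbids diffusion.
Huveneers \cite{huv}, who was motivated by the question above, found a weak form of it: for a function with two steps and an angle of
constant type, the sums are asymptotically normal along a subsequence of times $n$, with a variance of order $\ln n$.
Conze and Le Borgne \cite{con} extended this result.
Smooth systems of zero entropy with Gaussian fluctuations of size $\sqrt n$ have been constructed in
\cite{ddkn}\cite{dfk}\cite{col}. They are skew products, and their Gaussian behavior comes from a rapidly mixing group action on the fibre.
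In our case the fibre is a finite set.

Let $\T=\R/\Z$, and let $|x|_\T$ be the distance from $x$ to $\Z$. Tori carry their Lebesgue measure, and functions that agree
almost everywhere are identified. For $x,g\in\T$ and $e\in\T^p$, set
\begin{equation}\label{psi}
h(x,g)=\mathrm{sign}(|x|_\T-|g|_\T),\qquad \psi_e(x)=\prod_{i=1}^p h(x,e_i).
\end{equation}
So $\psi_e$ is an even function, with values $\pm1$, that changes sign at the points $\pm e_i$.
A \emph{pattern} is a point $\gamma=(\gamma^1,\gamma^2)\in\T^m\times\T^m$. It defines an uneven checkerboard on $\T^2$:
\[
\varphi_\gamma(x_1,x_2)=\psi_{\gamma^1}(x_1)\,\psi_{\gamma^2}(x_2).
\]
For $\alpha\in\R^2$, consider the map
\begin{equation}\label{system}
\T^2\times\{\pm1\}\rightarrow\T^2\times\{\pm1\}:(x,s)\mapsto(x+\alpha,\ s\,\varphi_\gamma(x)).
\end{equation}
It is an exchange of finitely many rectangles. Extensions of this kind go back to Veech \cite{vee}; their equidistribution
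in higher dimension is studied in \cite{bec}. The ergodic sums of the function $s$ are
\begin{equation}\label{yn}
y_n(x,s)=s\sum_{k=0}^{n-1}\ \prod_{l=0}^{k-1}\varphi_\gamma(x+l\alpha).
\end{equation}
We view them as random variables, $(x,s)$ being uniformly distributed, and we interpolate linearly between integer times.
Below, $B,B_1,B_2,B_3$ are independent standard Brownian motions, and processes converge in distribution
in the space of continuous functions of $t\in[0,1]$.

Our first result is that these sums diffuse normally, along the full sequence of times.

\begin{Proposition}\label{result1}
There exists $m_0$ such that the following holds for every even $m\ge m_0$.
For almost every $(\alpha,\gamma)\in\R^2\times\T^{2m}$, the limit
$\sigma^2(\alpha,\gamma)=\lim_n\|y_n\|^2_{\mathrm L^2}/n$ exists, it is finite and strictly positive, and
$y_{nt}/\sqrt n\toD\sigma B(t)$ as $n\rightarrow\infty$.
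\end{Proposition}

We now describe the billiard. Take three patterns $\Gamma=(\gamma(1),\gamma(2),\gamma(3))\in\T^{6m}$.
For $X\in\R^3$, let $\hat X_j\in\R^2$ be obtained by deleting the $j$th coordinate. We put two-sided mirrors on the set
\begin{equation}\label{mirrors}
\mathcal M_\Gamma=\bigcup_{j=1}^3\big\{X\in\R^3:\ X_j\in\tfrac12\Z,\ \ \varphi_{\gamma(j)}(\hat X_j)=-1\big\}.
\end{equation}
This set is $\Z^3$-periodic, with finitely many rectangles in each cell. A particle $X(t)$ moves along straight lines and is
reflected specularly by $\mathcal M_\Gamma$. Trajectories that meet an edge form a null set and are ignored.
If the initial velocity is $v$, all later velocities are of the form $(\pm v_1,\pm v_2,\pm v_3)$.
Modulo $\Z^3$, the motion is an eight-point extension of a linear flow on $\T^3$ (Section \ref{sec5}), so that its entropy is zero.
Here is our main result.

\begin{Proposition}\label{result2}
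Let $m\ge m_0$ be even. For almost every $\Gamma\in\T^{6m}$ and almost every $v\in\R^3$, the following holds.
If the initial velocity is $v$, and if $X(0)$ has any absolutely continuous distribution on $\R^3$, then
\[
\frac{X(Tt)}{\sqrt T}\ \toD\ \big(\sqrt{D_1}\,B_1(t),\sqrt{D_2}\,B_2(t),\sqrt{D_3}\,B_3(t)\big)
\quad\text{as}\quad T\rightarrow\infty,
\]
where $D_j=\frac12|v_j|\,\sigma^2\big(\hat v_j/2|v_j|,\gamma(j)\big)$ is finite and strictly positive.
\end{Proposition}

\begin{Corollary}\label{result3}
Let $m\ge m_0$ be even. For almost every $\Gamma$:

$1)$ if $X(0)$ has a bounded density with compact support, then for almost every $v$ one has
$\E|X(t)-X(0)|^2/t\rightarrow D_1+D_2+D_3$;

$2)$ if $(X(0),v)$ has a density on $\R^3\times\mathbf S^2$, the convergence in Proposition \ref{result2} still holds,
with random coefficients $D_j=D_j(v)$ independent of $B_1,B_2,B_3$.
\end{Corollary}

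\noindent\emph{Remark.} Three is the smallest dimension in which such an array can work.
The planar array leads to (\ref{yn}) with $\T$ in place of $\T^2$.
There, $y_{4q}=2y_{2q}$ unless one of the points $x+l\alpha$, $0\le l<4q$, is within $2|q\alpha|_\T$ of a discontinuity.
This has probability $\mathcal O(q|q\alpha|_\T)$, which goes to $0$ along a subsequence for almost every $\alpha$.
So $y_n/\sqrt n$ cannot have a non degenerate limit law.

\medskip
The proof has two main steps. We first show that the moments of order two and four are asymptotically Gaussian.
After averaging over the pattern, a correlation is bounded by an ergodic average for another pattern, built from the times
that appear in the correlation. This average loses a fixed factor at each scale where the new pattern has an isolated discontinuity.
(Isolated discontinuities are a classical tool for step cocycles \cite{vee}, and gains at many scales are used for instance in \cite{buf}.)
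Next, we shift $x_1$ by $2q\alpha_1$, where $q$ is a suitable denominator of $\alpha_1$.
Up to a global sign, this reverses a small proportion of the terms of $y_n$, and it does not change the law of $y_n$.
Together with the moments, these symmetries force the limit to be Gaussian.

\medskip
\noindent\emph{Question.} Our $m_0$ is very large, and we do not exhibit any particular pattern.
Does Proposition \ref{result2} hold for the ordinary checkerboard ($m=1$, all parameters equal to $1/4$), or for mirrors of positive thickness?

\medskip
Section \ref{sec2} contains the moment estimates. Section \ref{sec3}, which can be read separately, gives an abstract central limit theorem.
Proposition \ref{result1} is proved in Section \ref{sec4}, and the results on the billiard in Section \ref{sec5}.
We write $\C$ for positive constants whose value is unimportant.

\section{Moment Estimates}\label{sec2}

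Given an angle $\alpha\in\R$ and $e\in\T^p$, define $F_n[e]:\T\rightarrow\{\pm1\}$ for $n\in\Z$ by
\begin{equation}\label{cocycle}
F_1[e]=\psi_e,\qquad F_{n+l}[e](x)=F_n[e](x)\,F_l[e](x+n\alpha).
\end{equation}
Now let $\alpha=(\alpha_1,\alpha_2)$, where we may assume $\alpha_1,\alpha_2>0$, and let $\gamma$ be a pattern.
For $\iota=1,2$, let $F^\iota_n=F_n[\gamma^\iota]$ with the angle $\alpha_\iota$, and set
\[
c_\iota(a)=\int_\T F^\iota_a\dd x,\qquad R_A(k)=\sum_{|a|\le A}c_1(a+k)\,c_2(a).
\]
We embed $y_n$ in a larger family. For $d=(d',d'')\in\Z^2$, let $\delta_d=(d'\alpha_1/\alpha_2,\,d''\alpha_2/\alpha_1)$.
Let $x$ be uniform on $\T^2$, and let $(s_d)_{d\in\Z^2}$ be independent uniform signs, independent of $x$.
In this Section, $\E$ is the expectation over $x$ and these signs. For $n,k\in\Z$ and real $N\ge0$, set
\[
\xi_n^{d,k}=s_d\,F^1_{n+k}(x_1+\delta_{d,1})\,F^2_n(x_2+\delta_{d,2}),\qquad y_N^{d,k}=\sum_{0\le n<N}\xi_n^{d,k}.
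\]
Thus $y_n^{0,0}=y_n$ for integer $n$. By (\ref{cocycle}), the array $(\xi_n^{d,k})$ is stationary in each of the indices $n$, $k$ and $d$.
The index $k$ carries the symmetries mentioned in the Introduction. The index $d$ is needed only for the independence of the
three coordinates in Proposition \ref{result2}.

\begin{Proposition}\label{moments}
There exists $m_0$ such that, for $m\ge m_0$ and for almost every $(\alpha,\gamma)$:

$1)$ the limit $R(k)=\lim_{\nu\rightarrow\infty}R_{2^\nu}(k)$ exists for all $k\in\Z$;

$2)$ $\sup_{N\ge1}\|y_N^{0,0}\|_{\mathrm L^4}/\sqrt N<\infty$;

$3)$ as $N\rightarrow\infty$, the joint moments of order two and four of the variables $y^{d,k}_{Nt}/\sqrt N$ converge to those
of a centered Gaussian family $W^{d,k}_t$ with covariance
\[
\E\,W_{t_1}^{d_1,k_1}W_{t_2}^{d_2,k_2}=\mathbf 1_{d_1=d_2}\min(t_1,t_2)\,R(k_1-k_2).
\]
\end{Proposition}

The first four Lemmas concern a single irrational angle $\alpha$. For $e\in\T^p$, set
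\[
\mu_l(e)=\sup_{n\ge l}\Big\|\frac1n\sum_{k=0}^{n-1}F_k[e]\Big\|_{\mathrm L^\infty},\qquad \mu(e)=\inf_{l\ge1}\mu_l(e).
\]
The sequence $\mu_l(e)$ is non increasing and bounded by $1$. With $\chi(u)=(-1)^{\lfloor u\rfloor}$, one has
\begin{equation}\label{chi}
h(x,g)=\chi(x+g)\chi(x-g)=-h(g,x).
\end{equation}

\begin{Lemma}\label{duality}
Let $p$ be even, let $x_1,\dots,x_p\in\T$ be equal in pairs, and let $n_1,\dots,n_p\in\Z$.
Put $e_i=x_i+(n_i-\frac12)\alpha$. Then
\[
\Big|\int_{\T^m}\prod_{i=1}^pF_{n_i}[\gamma](x_i)\dd\gamma\Big|\le\mu(e)^m.
\]
\end{Lemma}
\emph{Proof.} The integral equals $(\int_\T G)^m$, where $G(g)=\prod_iF_{n_i}[g-\alpha/2](x_i)$ for $g\in\T$.
By (\ref{chi}), $h(x,g+\alpha/2)h(x,g-\alpha/2)=h(x+\alpha/2,g)h(x-\alpha/2,g)$. Along an orbit this telescopes:
\[
F_n[g+\alpha/2](x)\,F_n[g-\alpha/2](x)=h(x-\alpha/2,g)\,h\big(x+(n-\tfrac12)\alpha,g\big)\qquad(n\in\Z).
\]
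In the product over $i$, the factors $h(x_i-\alpha/2,g)$ cancel in pairs. So $G(g+\alpha)=G(g)\psi_e(g)$, and
$G(g+k\alpha)=G(g)F_k[e](g)$. Hence $\int G=\int G\cdot\frac1n\sum_{k<n}F_k[e]$ for every $n\ge1$. $\square$

\medskip
Fix $\eta=10^{-6}$. We also fix an integer $K$, large enough in terms of $\eta$ for the estimates below.
Call a level $j\ge0$ \emph{regular} if each of the two windows
\[
(K^j,\,K^{j+\eta}]\qquad\text{and}\qquad[2K^{j+1-\eta},\,K^{j+1}/2]
\]
contains the denominator of a convergent of $\alpha$. Put $r_j=K^{-j-1+\eta}$.
If $q$ is such a denominator, then $|k\alpha|_\T>1/2q$ for $0<k<q$, and $q$ consecutive points of an orbit leave gaps shorter than $2/q$.
So, at a regular level,
\begin{align}
&|k\alpha|_\T>K^{-j-\eta}/2>r_j\quad\text{for }0<|k|\le K^j,\label{separated}\\
&\text{any $K^{j+1}/2$ or more consecutive points of an orbit meet every open arc of length $r_j$.}\label{dense}
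\end{align}

For $\C_0\ge2$, let $\Omega=\Omega(\C_0)$ be the set of $\alpha\in[1/\C_0,\C_0]$ such that $|k\alpha|_\T\ge k^{-1-\eta}/\C_0$
for all $k\ge1$, and such that, for every $J$, at most $\eta J+\C_0$ levels $j<J$ are not regular.
From now on, constants may depend on $\C_0$. If $\alpha\in\Omega$ and $\lambda\ge1$, then
\begin{equation}\label{arc}
\text{an arc of length $\lambda/N$ contains $n\alpha$ for at most $\C\lambda N^\eta$ integers $n\in[0,N)$.}
\end{equation}

\begin{Lemma}\label{typical}
Almost every $\alpha>0$ belongs to $\Omega(\C_0)$ for some $\C_0$.
\end{Lemma}
\emph{Proof.} The Diophantine condition is standard. Let $a_n$ and $q_n$ be the partial quotients and the denominators of $\alpha$.
The windows are disjoint, and have logarithmic length at least $\frac\eta2\ln K$.
A window of a level $j<J$ without denominator lies in some $[q_{n-1},q_n]$ with $q_{n-1}\le K^J$, and so $n\le3J\ln K+2$.
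Since $q_n/q_{n-1}\le a_n+1$, the number of levels $j<J$ that are not regular is at most
\[
\frac2{\eta\ln K}\sum_{n\le3J\ln K+2}\ln(a_n+1)\,\mathbf 1_{a_n+1\ge K^{\eta/2}}.
\]
The function $\ln(a_1+1)$ is integrable for the Gauss measure. For $K$ large, the summand thus has mean less than $\eta^2/7$,
and the ergodic theorem for the Gauss map concludes. $\square$

\medskip
Let $\mathcal C_j$ be the set of $t\in\T$ such that $|t+k\alpha|_\T\le r_j$ for some $|k|\le K^j$.
Define $\mathcal C_j^+$ in the same way with $2r_j$. For $e\in\T^p$, say that $e_i$ is \emph{isolated} at level $j$ if none of the numbers
$2e_i$ and $e_i\pm e_l$ ($l\ne i$) belongs to $\mathcal C_j$. A level is \emph{useful} for $e$ if it is regular and
some $e_i$ is isolated at this level.

\begin{Lemma}\label{gain}
If $j$ is useful for $e$, then $\mu_{K^{j+1}}(e)\le(1-\frac1{2K})\,\mu_{K^j}(e)$.
\end{Lemma}
\emph{Proof.} Write $l=K^j$, $r=r_j$, $F_k=F_k[e]$, $\mu_l=\mu_l(e)$, and let $z=e_i$ be isolated.
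By (\ref{separated}), for $0<|k|\le l$ the function $\psi_e(x+k\alpha)$ is constant on the arc $(z-r,z+r)$.
On this arc, $\psi_e(x)$ changes sign exactly once, at $z$. So, on the arc,
\[
\sum_{-l<k\le0}F_k(x)=S,\qquad\sum_{0<k\le l}F_k(x)=\psi_e(x)\,S',
\]
where $S,S'$ are constants with $|S|,|S'|\le l\mu_l$. One of the numbers $|S\pm S'|$ is at most $l\mu_l$.
Hence $|\sum_{-l<k\le l}F_k|\le l\mu_l$ on one half $I$ of the arc, although this sum has $2l$ terms.

Let $n\ge Kl$ and $x\in\T$. Cut $[0,n)$ into blocks of integers with lengths $L\in[Kl,2Kl)$.
In a block, discard the first $2l$ and the last $2l$ integers. By (\ref{dense}), one of the remaining integers $n_0$ satisfies $x+n_0\alpha\in I$.
The block is the union of $(n_0-l,n_0+l]$ and of two intervals of length at least $l$.
By (\ref{cocycle}), for almost every $x$ the sum of $F_k(x)$ over the block has modulus at most
$l\mu_l+(L-2l)\mu_l\le(1-\frac1{2K})L\mu_l$. It remains to add up the blocks. $\square$

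\medskip
We now choose $m_0$ such that $(1-\frac1{2K})^{\eta m_0}\le K^{-8}$, and we assume $m\ge m_0$. By Lemma \ref{gain},
\begin{equation}\label{useful}
\mu(e)^m\le K^{-8J}\quad\text{if at least $\eta J$ levels $j<J$ are useful for $e$.}
\end{equation}
Let $\mathcal B_J$ be the set of $t\in\T$ that belong to $\mathcal C_j$ for at least $J/20$ levels $j<J$.
Define $\mathcal B_J^+$ in the same way with $\mathcal C_j^+$.

\begin{Lemma}\label{covering}
Let $\alpha\in\Omega$ and $p\le8$.

$1)$ For $N\ge1$, one has $\mu^m\le\mathbf 1_{\mathcal E}+N^{-8}$ on $\T^p$, where $\mathcal E$ is a union of at most
$\C N^{p/2+48\eta}$ cubes of side at most $1/N$.

$2)$ The measure of $\mathcal B_J^+$ is at most $\C K^{-J/25}$.

$3)$ If none of the numbers $2e_1$ and $e_1\pm e_l$ $(l\ne1)$ belongs to $\mathcal B_J$, then $\mu(e)^m\le\C K^{-8J}$.
\end{Lemma}
\emph{Proof.} We use $K$-adic intervals and cubes; those of generation $j$ have side $K^{-j}$.
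Let $j$ be regular. By (\ref{separated}), an arc of length $3K^{-j}$ contains $\mathcal O(K^\eta)$ points $k\alpha$ with $|k|\le K^j$. Therefore
\begin{equation}\label{local}
\text{inside an arc of length $2K^{-j}$, the set $\mathcal C_j^+$ meets $\mathcal O(K^{2\eta})$ intervals of generation $j+1$,}
\end{equation}
with an absolute implied constant.

Let us show 1). Fix a regular $j$ and a cube of generation $j$. We count its subcubes of generation $j+1$ that contain a point $e$
for which $j$ is not useful. For each $i$, choose a relation $2e_i\in\mathcal C_j$ or $e_i\pm e_l\in\mathcal C_j$; the number of possible choices is bounded.
The relations form a graph on $\{1,\dots,p\}$. Each component is a single vertex with a loop, or has at least two vertices.
Choose a root in each component of the second kind; there are at most $p/2$ roots.
There are $K$ possible intervals for each root. By (\ref{local}), following the loops and a spanning forest, there are then
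$\mathcal O(K^{2\eta})$ possible intervals for each other coordinate. For $K$ large, this gives at most $K^{p/2+3\eta p}$ subcubes.

Let $J$ be minimal with $K^J\ge N$, and consider the points with fewer than $\eta J$ useful levels $j<J$.
There are at most $2^J\le K^{\eta J}$ possibilities for the set of these levels. Once it is fixed, the previous count applies at all levels but
at most $2\eta J+\C_0$, where we use the trivial bound $K^p$. These points are thus covered by $\C K^{(p/2+6\eta p)J}$ cubes of generation $J$.
Together with (\ref{useful}), this gives 1).

A point of $\mathcal B_J^+$ lies in $\mathcal C_j^+$ for at least $J/20-\eta J-\C_0$ regular levels $j<J$.
Fix the set of these levels. At each of them, by (\ref{local}), a proportion at most $K^{-1+3\eta}$ of the subintervals survives.
The measure is thus at most $2^JK^{-(1-3\eta)(J/20-\eta J-\C_0)}$, which gives 2).

In 3) there are at most $15$ numbers, so $e_1$ is isolated at $J/4$ levels $j<J$ at least.
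If $J$ is large in terms of $\C_0$, at least $\eta J$ of them are regular, and (\ref{useful}) applies. $\square$

\medskip
We return to two angles. In the next Lemma, one coordinate gives a bound which is almost of the diffusive order, and the other
one provides a power saving. Set $b=1/2000$. For $p\in\{2,4\}$, for given $(d_i,k_i)_{i\le p}$, and for a set $\mathcal S$ of integer
points of $[0,N)^p$, let
\[
\Sigma=\sum_{n\in\mathcal S}\E\prod_{i=1}^p\xi_{n_i}^{d_i,k_i}.
\]

\begin{Lemma}\label{far}
$1)$ Suppose that all the $d_i$ vanish, and that $|n_1-n_i|\ge N^{1/10}$ for $n\in\mathcal S$ and $i\ne1$.
Then, uniformly in $\alpha_1\in\Omega$ and in the $k_i$,
\[
\int_\Omega\int_{\T^{2m}}\Sigma^2\dd\gamma\dd\alpha_2\le\C N^{p-b}.
\]

$2)$ Suppose that $p=4$, that $d_1=d_2=0$ and $d_3=d_4=d\ne0$, and that $|n_1-n_2|\ge N^{1-2b}$ for $n\in\mathcal S$.
Then, with $\C$ depending on $d$ and the $k_i$,
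\[
\int_{\Omega^2}\int_{\T^{2m}}\Sigma^2\dd\gamma\dd\alpha\le\C N^{4-b}.
\]
\end{Lemma}
\emph{Proof.} We may assume that $N$ is large. Put
\[
u^1_i=d_i'\alpha_1/\alpha_2+(k_i-\tfrac12)\alpha_1,\qquad u_i^2=d_i''\alpha_2/\alpha_1-\tfrac12\alpha_2 .
\]
For integer points $n,n'\in[0,N)^p$ and for $x,x'\in\T$, define $e^\iota\in\T^{2p}$ by
\[
e^\iota_i=x+u_i^\iota+n_i\alpha_\iota,\qquad e^\iota_{p+i}=x'+u_i^\iota+n_i'\alpha_\iota\qquad(1\le i\le p).
\]
Let $M_\iota(n,n')=\iint\mu(e^\iota)^m\dd x\dd x'$, where $\mu$ refers to the angle $\alpha_\iota$.
In both cases the signs $s_d$ cancel, and each term of $\Sigma$ is the product of an integral over $x_1$ and an integral over $x_2$.
Expanding the square and using Lemma \ref{duality}, we get
\begin{equation}\label{square}
\int\Sigma^2\dd\gamma\le\sum_{n\in\mathcal S}\sum_{n'}M_1(n,n')\,M_2(n,n').
\end{equation}
In case 2) we assume $d'\ne0$. Otherwise $d''\ne0$, and we exchange the two coordinates in what follows;
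this is possible because $u^\iota_i$ is linear in $\alpha_\iota$ for both values of $\iota$.

Put $A=N^{1/10}$ and $\lambda=1$ in case 1), and $A=N^{1-2b}$ and $\lambda=N^{2b}$ in case 2).
Fix $\alpha_1\in\Omega$, and cut $[1/\C_0,\C_0]$ into intervals $I$ with lengths between $1/2A$ and $1/A$.
When $\alpha_2$ runs through $I$, the point $e^1$ moves by at most $\C\lambda/N$ (in case 1) it does not move).
By point 1) of Lemma \ref{covering} on $\T^{2p}$, and by (\ref{arc}),
\begin{equation}\label{sharp}
\sum_{n,n'}\ \sup_{\alpha_2\in I}M_1(n,n')\le\C N^{p+48\eta}(\lambda N^\eta)^{2p}+N^{2p-8}\le\C\lambda^8N^{p+56\eta}.
\end{equation}

Next we claim that
\begin{equation}\label{weak}
\int_{I\cap\Omega}M_2(n,n')\dd\alpha_2\le\C|I|A^{-1/50}\quad\text{if $|n_1-n_i|\ge A$ for $2\le i\le p$.}
\end{equation}
Let $J$ be maximal with $K^{2J}\le A$, and fix $\alpha_*\in I\cap\Omega$.
For $j<J$ one has $K^j/A\le r_j$. So $\mathcal B_J(\alpha_2)\subset\mathcal B_J^+(\alpha_*)$ for all $\alpha_2\in I$,
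and the last set has measure at most $\C A^{-1/50}$.
Let $(x,x',\alpha_2)$ be uniform on $\T^2\times I$, and write $e=e^2$.
The numbers $2e_1$, $e_1+e_i$ and $e_1\pm e_{p+i}$ are uniform on $\T$.
For $2\le i\le p$, the number $e_1-e_i$ is a linear function of $\alpha_2$ with slope at least $A/2$ in modulus, so that it has a bounded density on $\T$.
Each of these numbers thus lies in $\mathcal B_J^+(\alpha_*)$ with probability at most $\C A^{-1/50}$.
Point 3) of Lemma \ref{covering} gives (\ref{weak}).

By (\ref{sharp}) and (\ref{weak}), the points $n$ with $|n_1-n_i|\ge A$ for all $i\ne1$ contribute at most
$\C\lambda^8A^{-1/50}N^{p+56\eta}$ to the integral of (\ref{square}) over $\alpha_2\in\Omega$.
In both cases, this is at most $\C N^{p-b}$. This proves 1).

In case 2), it remains to consider the points with $|n_1-n_3|<A$ or $|n_1-n_4|<A$. These two situations are alike.
Fix $a=n_3-n_1$, as well as $x,x'$, and use $M_2\le1$.
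The point $e^1$ depends on $\alpha_2$ only through $t=d'\alpha_1/\alpha_2\in\T$, which has a bounded density.
Suppose that $e^1$ lies in a given cube of $\mathcal E$.
By (\ref{arc}), there are at most $\C N^\eta$ possible values for each of $n_1,n_2,n_1',n_2'$.
Then $n_3$ is known, which confines $t$ to an arc of length $1/N$.
For each such $t$, there are at most $\C N^\eta$ values for each of $n_4,n_3',n_4'$.
Summing over the cubes and over $|a|<A$, we get a contribution at most
$\C A\,(N^{4+48\eta}N^{7\eta-1}+N^{-1})\le\C N^{4-b}$. $\square$

\medskip
\noindent\emph{Proof of Proposition \ref{moments}.}
By Lemma \ref{typical}, we may restrict $\alpha$ to $\Omega^2$.
We first take all $d_i=0$, and rational $t_i\in(0,1]$. Let $N$ and $A$ be integers with $N^{1/10}\le A\le2N^{1/10}$.
Expand $\E\prod_{i\le p}y_{Nt_i}^{0,k_i}$ as a sum over $(n_1,\dots,n_p)$.
Let $\Sigma_N$ be the sum of the terms in which some $n_i$ is at distance more than $A$ from all the others.
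Sorting them according to the first such $i$, we see that $\Sigma_N$ satisfies the bound in point 1) of Lemma \ref{far}.

Let $p=2$. Since $\E\,\xi_{n+a}^{0,k_1}\xi_n^{0,k_2}=c_1(a+k_1-k_2)c_2(a)$, one has, uniformly in $k_1,k_2$,
\begin{equation}\label{second}
\E\,y_{Nt_1}^{0,k_1}y_{Nt_2}^{0,k_2}=N\min(t_1,t_2)R_A(k_1-k_2)+\mathcal O(A^2)+\Sigma_N.
\end{equation}
Take $t_1=t_2=1$ and $N=A^{10}$, and compare (\ref{second}) for $A$ and for $2A$.
This shows that $R_{2A}(k)-R_A(k)$ has norm at most $\C A^{-5b}$ in $\mathrm L^2(\Omega\times\T^{2m})$, as a function of $(\alpha_2,\gamma)$.
Summing over the powers of two, we obtain 1). We also obtain, uniformly in $\alpha_1\in\Omega$ and $k\in\Z$,
\begin{equation}\label{tail}
\int_\Omega\int_{\T^{2m}}|R(k)-R_A(k)|^2\dd\gamma\dd\alpha_2\le\C A^{-10b}\qquad(A=2^\nu).
\end{equation}
From now on, $A$ is the power of two in $[N^{1/10},2N^{1/10})$.

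Let $p=4$. Join $i$ and $l$ when $|n_i-n_l|\le A$. For a term which is not in $\Sigma_N$, this graph has no isolated vertex.
So it consists of two disjoint edges, or it is connected, and the latter happens for $\mathcal O(NA^3)$ terms. Thus
\begin{equation}\label{fourth}
\E\prod_{i=1}^4y_{Nt_i}^{0,k_i}=\E(P_{12}P_{34}+P_{13}P_{24}+P_{14}P_{23})+\mathcal O(NA^3)+\Sigma_N,
\end{equation}
where $P_{il}$ is the sum of the terms of $y_{Nt_i}^{0,k_i}y_{Nt_l}^{0,k_l}$ with $|n_i-n_l|\le A$. By (\ref{cocycle}),
\[
\xi_{n+a}^{0,k_i}\xi_n^{0,k_l}=F^1_{a+k_i-k_l}(x_1+k_l\alpha_1+n\alpha_1)\,F_a^2(x_2+n\alpha_2).
\]
For fixed $|a|\le A$, this is the value at $x+n\alpha$ of a function which is constant on each of $\mathcal O(A^2)$ rectangles,
and whose integral is $c_1(a+k_i-k_l)c_2(a)$.
By a theorem of Schmidt \cite{sch}, for almost every $\alpha$, the number of points of $\{n\alpha\}_{0\le n<N}$ in a rectangle of $\T^2$
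differs from $N$ times its area by $\mathcal O(\ln^4N)$, uniformly in the rectangle. Hence, uniformly in $x$,
\[
P_{il}/N=\min(t_i,t_l)R_A(k_i-k_l)+\mathcal O(A^3N^{-1}\ln^4N)\ \rightarrow\ \min(t_i,t_l)R(k_i-k_l).
\]

By Lemma \ref{far} and the Borel-Cantelli lemma, for almost every $(\alpha,\gamma)$, one has $\Sigma_N/N^{p/2}\rightarrow0$ along
the two sequences $N=2^\nu$ and $N=\nu^{2/b}$. By (\ref{second}) and (\ref{fourth}), the moments have the required limits along these sequences.
The first sequence gives 2) for powers of two, and then for all $N$ by binary expansion and stationarity.
By 2) and stationarity, $y^{d,k}_{Nt}/\sqrt N$ changes little in $\mathrm L^4$ when $N$ is large and $N,t$ are multiplied by factors close to $1$.
Consecutive terms of the second sequence have ratios tending to $1$, so the convergence extends to all real $N\rightarrow\infty$
and all $t_i\in[0,1]$. Rescaling $N$ removes the condition $t_i\le1$.

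We finally allow arbitrary $d_i$. If some value occurs an odd number of times, the moment vanishes, as does the Gaussian one.
By stationarity in $d$, the only case left is $d_1=d_2=0$, $d_3=d_4=d\ne0$. As above, we take rational $t_i\le1$ and $N=\nu^{2/b}$. Put
\[
V=y_{Nt_1}^{0,k_1}y_{Nt_2}^{0,k_2}/N,\qquad V'=y_{Nt_3}^{d,k_3}y_{Nt_4}^{d,k_4}/N.
\]
We have to show that $\E VV'-\E V\,\E V'\rightarrow0$.
Let $L$ be an integer such that $Lt_1,Lt_2\in\Z$, and cut $[0,N)$ into $L$ equal blocks.
Write $V=V_1+V_2$, where $V_1$ contains the terms with $n_1,n_2$ in equal or adjacent blocks.
In $V_2$ one has $|n_1-n_2|\ge N/L$. By point 2) of Lemma \ref{far} and Borel-Cantelli, $\E V_2V'\rightarrow0$ almost everywhere.
The moments already computed show that $\E V_2\rightarrow0$ and $\limsup_N\|V_1-\E V_1\|_{\mathrm L^2}^2\le\C/L$.
Indeed, the Gaussian counterpart of $V_1$ is a sum of at most $3L$ products of two increments; each has variance $\mathcal O(L^{-2})$
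and is independent of all but a bounded number of the others.
Since $V'$ is bounded in $\mathrm L^2$, one gets $\limsup_N|\E VV'-\E V\,\E V'|\le\C L^{-1/2}$, and $L$ is arbitrarily large. $\square$

\section{Central Limit Theorem}\label{sec3}

Foia\c s and Str\u atil\u a \cite{foi} discovered that some covariances force an ergodic stationary process to be Gaussian.
The next result is of the same kind. Hypothesis 2) is a form of the $\kappa$-weak mixing of Katok and Stepin (see \cite{stp}).
The proof uses small perturbations that preserve the law, as in Stein's method \cite{ste}, and fourth moments play a role
similar to the one they have in \cite{nua}.

\begin{Proposition}\label{clt}
For each $N$, let $(Z_N^k)_{k\in\Z}$ be identically distributed real random variables on a common probability space. Suppose that

$1)$ as $N\rightarrow\infty$, their joint moments of order two and four converge to those of a centered stationary Gaussian sequence
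with covariance function $r$;

$2)$ for arbitrarily small $\kappa>0$, there are integers $(k_j)_{j\ge1}$ such that $r(k_j+k)\rightarrow(1-\kappa)r(k)$ for every $k\in\Z$.\\
Then $Z_N^0$ converges in distribution to the centered normal law of variance $r(0)$.
\end{Proposition}
\emph{Proof.} The variables $Z_N^0$ are bounded in $\mathrm L^2$. So it is enough to identify the characteristic function $\Phi$ of a limit
along a subsequence, and $\Phi$ is of class $\mathcal C^1$. Fix $\kappa<1$ as in 2), and put
\[
Y_j=Z_N^{k_j}-(1-\kappa)Z_N^0,\qquad w=(2\kappa-\kappa^2)\,r(0).
\]
As $N\rightarrow\infty$, $\E Y_iY_j$ tends to
\[
\rho_{ij}=r(k_j-k_i)-(1-\kappa)\big(r(k_i)+r(k_j)\big)+(1-\kappa)^2r(0).
\]
As $j\rightarrow\infty$, one has $\rho_{jj}\rightarrow w$, and $\rho_{ij}\rightarrow0$ for fixed $i$.
Passing to a subsequence of $(k_j)$, we assume that $|\rho_{jj}-w|\le\kappa2^{-j}$, and that $|\rho_{ij}|\le2^{-j}$ for $i<j$.
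By 1), the covariance of $Y_i^2$ and $Y_j^2$ tends to $2\rho_{ij}^2$. Therefore
\begin{equation}\label{lln}
\lim_{L\rightarrow\infty}\limsup_{N\rightarrow\infty}\Big(\Big\|\frac1L\sum_{j=1}^LY_j\Big\|_{\mathrm L^2}
+\Big\|\frac1L\sum_{j=1}^LY_j^2-w\Big\|_{\mathrm L^2}\Big)=0.
\end{equation}
Moreover, $\limsup_N\E|Y_j|^3\le(3\rho_{jj}^2)^{3/4}\le\C\kappa^{3/2}$, where $\C$ depends only on $r(0)$.

Fix $u\in\R$. Since $Z_N^{k_j}$ has the law of $Z_N^0$,
\[
\E\,e^{iuZ_N^0}=\E\Big[e^{iu(1-\kappa)Z_N^0}\,\frac1L\sum_{j=1}^L\Big(1+iuY_j-\frac{u^2}2Y_j^2+\mathcal O(|uY_j|^3)\Big)\Big].
\]
Let $N\rightarrow\infty$ along the subsequence, and then $L\rightarrow\infty$. By (\ref{lln}),
\[
\Phi(u)=\Phi((1-\kappa)u)\,\big(1-\kappa\,r(0)u^2\big)+\mathcal O(\kappa^{3/2}).
\]
Dividing by $\kappa$ and letting $\kappa\rightarrow0$, we find $u\Phi'(u)=-r(0)u^2\Phi(u)$. So $\Phi(u)=e^{-r(0)u^2/2}$. $\square$

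\section{Proof of Proposition \ref{result1}}\label{sec4}

We first check hypothesis 2) of Proposition \ref{clt}. Call an angle \emph{rich} if every positive integer occurs infinitely often
among its partial quotients. Almost every angle is rich, by ergodicity of the Gauss map.

\begin{Lemma}\label{rigid}
Let $\alpha\in\R$ be rich, let $m\ge1$ be arbitrary, and let $\epsilon>0$. For $\gamma\in\T^m$, write $c(a)=\int F_a[\gamma]\dd x$.
There exist $\kappa\in(0,\epsilon)$ and increasing positive integers $q_j$, independent of $\gamma$, such that $|q_j\alpha|_\T\rightarrow0$ and

$1)$ $c(2q_j+a)-c(2q_j)c(a)\rightarrow0$ for every $\gamma$ and every $a\in\Z$;

$2)$ along any given subsequence, $1-\kappa$ is a limit point of $c(2q_j)$ for almost every $\gamma$.
\end{Lemma}
\emph{Proof.} If a convergent $p/q$ is followed by the partial quotient $a$, then $1/(a+2)<q|q\alpha-p|<1/a$.
So there are convergents $p_j/q_j$ with $q_j|q_j\alpha-p_j|\rightarrow\theta$, where $0<\theta<\min(1,\epsilon)/20m$. Put $\kappa=4m\theta$.

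Write $F_n=F_n[\gamma]$ and $\psi=\psi_\gamma$. One has
$F_{2q_j}(x+\alpha)F_{2q_j}(x)=\psi(x+2q_j\alpha)\psi(x)\rightarrow1$ in $\mathrm L^2$.
Every weak limit point of $F_{2q_j}$ is thus invariant under the rotation, hence constant. So $F_{2q_j}-c(2q_j)\rightharpoonup0$.
Since $F_{2q_j+a}(x)=F_{2q_j}(x)F_a(x+2q_j\alpha)$, and the last factor tends to $F_a$ in $\mathrm L^2$, we get 1).

Let $p/q=p_j/q_j$ and $\delta=q\alpha-p$. Then
\[
F_{2q}(x)=\prod_{l=0}^{q-1}\psi(x+l\alpha)\,\psi(x+l\alpha+\delta)=(-1)^{n(x)},
\]
where $n(x)$ counts those arcs that contain $x$, among the $2mq$ arcs of length $|\delta|$ with endpoints
$\pm\gamma_i-l\alpha$ and $\pm\gamma_i-l\alpha-\delta$. Each arc lies within $2|\delta|$ of the corresponding point $\pm\gamma_i-lp/q$.
For $j$ large, the arcs are therefore disjoint as soon as the $2m$ points $\pm q\gamma_i\in\T$ are at mutual distances greater than $5\theta$.
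In that case $c(2q)=1-4mq|\delta|$. As $5\theta<1/2m$, the condition says that $q\gamma$ lies in a fixed non empty open subset of $\T^m$.
By Weyl's theorem \cite{kui}, if $q$ runs through any given sequence of distinct integers, $q\gamma$ is equidistributed in $\T^m$
for almost every $\gamma$. This gives 2). $\square$

\begin{Lemma}\label{kappa}
Let $m\ge m_0$. For almost every $(\alpha,\gamma)$, there are arbitrarily small $\kappa>0$ for which one can find increasing positive integers $q_j$ with
\begin{equation}\label{kappamix}
R(2q_j+k)\rightarrow(1-\kappa)R(k)\quad\text{for every }k\in\Z.
\end{equation}
\end{Lemma}
\emph{Proof.} Fix $\epsilon>0$ and a rich $\alpha_1\in\Omega$, and take $\kappa$ and $q_j$ from Lemma \ref{rigid}.
For fixed $A$ and $k$, point 1) of that Lemma shows that $R_A(2q_j+k)-c_1(2q_j)R_A(k)\rightarrow0$ boundedly.
The bound (\ref{tail}) is uniform in $k$. Hence
\[
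R(2q_j+k)-c_1(2q_j)R(k)\rightarrow0\quad\text{in }\mathrm L^2(\Omega\times\T^{2m}).
\]
Along a subsequence that does not depend on $(\alpha_2,\gamma)$, the convergence holds almost everywhere, for all $k$.
By point 2) of Lemma \ref{rigid}, for almost every $\gamma$ one has $c_1(2q_j)\rightarrow1-\kappa$ along a further subsequence.
We conclude by Fubini's theorem, letting $1/\epsilon$ and $\C_0$ tend to infinity through the integers. $\square$

\begin{Lemma}\label{joint}
Let $m\ge m_0$. For almost every $(\alpha,\gamma)$, the finite dimensional distributions of the processes $(y^{d,0}_{Nt}/\sqrt N)_{t\ge0}$, $d\in\Z^2$,
converge jointly to those of independent Brownian motions of variance $R(0)t$.
\end{Lemma}
\emph{Proof.} Consider a finite linear combination $Z_N^k=\sum_i\lambda_i\,y_{Nt_i}^{d_i,k}/\sqrt N$. Its law does not depend on $k$.
By Proposition \ref{moments} and Lemma \ref{kappa}, Proposition \ref{clt} applies with
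$r(k)=R(k)\sum_{i,l}\lambda_i\lambda_l\mathbf 1_{d_i=d_l}\min(t_i,t_l)$. $\square$

\medskip
It remains to exclude a vanishing variance. We do so by a zero-one law.

\begin{Lemma}\label{positive}
If $m\ge m_0$ is even, then $R(0)>0$ for almost every $(\alpha,\gamma)$.
\end{Lemma}
\emph{Proof.} Fix $\alpha$ outside a null set. By (\ref{tail}), we may assume that $R_{2^\nu}(0)\rightarrow R(0)$ in $\mathrm L^2(\T^{2m})$.
As $m$ is even,
\[
\int c_\iota(a)\dd\gamma^\iota=\int_\T\Big(\int_\T F_a[g](x)\dd g\Big)^m\dd x\ge0,
\]
and $c_\iota(0)=1$. Hence $\int R(0)\dd\gamma\ge1$, and the set $\mathcal Z=\{\gamma:R(0)=0\}$ does not have full measure.
The $2m$ translations $\gamma^\iota_i\mapsto\gamma_i^\iota+\alpha_\iota$ generate an ergodic action on $\T^{2m}$.
So it is enough to show that each of them maps almost every point of $\mathcal Z$ into $\mathcal Z$.
Since $R(0)$ is symmetric in the two coordinates, we take $\iota=1$.

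Let $\gamma_{i,k}$ be the pattern obtained from $\gamma$ by adding $k\alpha_1$ to $\gamma^1_i$.
Almost every $\gamma\in\mathcal Z$ has the following three properties. Proposition \ref{moments} and Lemma \ref{kappa} hold for all the $\gamma_{i,k}$.
The orbits of the $2m$ points $\pm\gamma_i^1$ under the rotation by $\alpha_1$ are disjoint.
Finally, by Poincar\'e recurrence, there is $k_0$ such that, for each $i$, one has $\gamma_{i,k}\in\mathcal Z$
for some $k\in[1,k_0]$ and for some $k\in[-k_0,-1]$. Fix such a $\gamma$.

Let $\mathcal V$ be the vector space of the step functions on $\T$ whose jumps lie on these $2m$ orbits.
We say that a jump at $\pm\gamma_i^1-l\alpha_1$ has \emph{height} $l$. Let $\mathcal N$ be the subspace of the $w\in\mathcal V$ such that
\[
\Big\|\sum_{n=0}^{N-1}w(x_1+n\alpha_1)\,F_n^1(x_1)F_n^2(x_2)\Big\|_{\mathrm L^2}=o(\sqrt N).
\]
Put $Uw(x)=\psi_{\gamma^1}(x)w(x+\alpha_1)$, so that $U^nw(x)=F_n^1(x)w(x+n\alpha_1)$.
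Replacing $w$ by $Uw$ translates the above sum in $x_1$ and multiplies it by a sign. So $\mathcal V$ and $\mathcal N$ are invariant under $U$ and $U^{-1}$.
Define
\[
u_{i,k}(x)=\prod_l\chi(x+\gamma_i^1+l\alpha_1)\,\chi(x-\gamma_i^1-(l+1)\alpha_1),
\]
where $0\le l<k$ if $k>0$, and $k\le l<0$ if $k<0$. Then $u=u_{i,k}$ belongs to $\mathcal V$.
By (\ref{chi}), passing from $\gamma$ to $\gamma_{i,k}$ multiplies $F^1_n(x)$ by $u(x)u(x+n\alpha_1)$.
So the objects $\mathcal N'$ and $U'$ attached to $\gamma_{i,k}$ satisfy
\begin{equation}\label{gauge}
w\in\mathcal N'\Leftrightarrow uw\in\mathcal N,\qquad U'w=u\,U(uw).
\end{equation}
In particular, $\gamma_{i,k}\in\mathcal Z$ if and only if $u_{i,k}\in\mathcal N$.

We claim that $\mathcal V/\mathcal N$ has finite dimension.
For $k>0$, $u_{i,k}$ jumps at the heights $0,\dots,|k|-1$ on the orbit of $-\gamma_i^1$, and at the heights $-|k|,\dots,-1$ on the orbit of $\gamma_i^1$.
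For $k<0$, the two orbits are exchanged. The jumps of $F_n^1$ have heights in $[0,n-1]$ if $n>0$, and in $[n,-1]$ if $n<0$.
So, for $n\ge0$, $U^nu_{i,k}$ has a single highest jump, of height $n+|k|-1$, and no jump below $-|k|$.
For $n\le0$, it has a single lowest jump, of height $n-|k|$, and no jump above $|k|$.
By choosing $i$ and the sign of $k$, we can place this extreme jump on any of the $2m$ orbits, with $u_{i,k}\in\mathcal N$ and $|k|\le k_0$.
Given $w\in\mathcal V$, we subtract multiples of these functions to remove its jumps above $k_0$, starting from the highest,
and then its jumps below $-k_0$, starting from the lowest. The result has all its jumps in a fixed finite set. This proves the claim.

Now let $u=u_{i,1}$, and let $R'$ be the function $R$ attached to $\gamma_{i,1}$.
By the claim, $P(U)u\in\mathcal N$ for some non zero polynomial $P=\sum_kP_kz^k$. By (\ref{gauge}), $P(U')1\in\mathcal N'$.
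The sum associated with $U'^k1$ is, up to the sign $s_0$, the sum $y_N^{0,k}$ for the pattern $\gamma_{i,1}$. So Proposition \ref{moments} gives
\[
0=\sum_{k,l}P_kP_l\,R'(k-l)=\int_{|z|=1}|P(z)|^2\dd\rho(z),
\]
where $\rho$ is the positive measure whose Fourier coefficients are the $R'(k)$. Hence $\rho$ is carried by a finite set.
But (\ref{kappamix}) says that $z^{2q_j}\rightharpoonup1-\kappa$ in $\mathrm L^2(\rho)$ for some $\kappa\in(0,1)$, which is impossible at an atom.
So $\rho=0$, and $\gamma_{i,1}\in\mathcal Z$. $\square$

\medskip
\noindent\emph{Proof of Proposition \ref{result1}.}
By Proposition \ref{moments}, $\sigma^2=R(0)$, which is positive by Lemma \ref{positive}.
Lemma \ref{joint} gives the convergence of the finite dimensional distributions.
By stationarity and point 2) of Proposition \ref{moments}, $\E|y_t-y_{t'}|^4\le\C|t-t'|^2$ for all $t,t'\ge0$.
Tightness follows from Kolmogorov's criterion. $\square$

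\section{Proof of Proposition \ref{result2} and Corollary \ref{result3}}\label{sec5}

The array is invariant under the reflections $X_j\mapsto-X_j$, so we assume that all $v_j>0$.
Write the velocity at time $t$ as $(s_j(t)v_j)_j$, with $s_j(t)=\pm1$, and put $z_j(t)=s_j(t)X_j(t)\in\T$.
When $s_j$ changes, one has $X_j\in\frac12\Z$, and so $X_j=-X_j$ in $\T$. Therefore $z(t)=z+tv$, where $z=z(0)$.
The patterns are even in each variable. So $s_j$ changes exactly when
\[
z_j(t)\in\{0,\tfrac12\}\quad\text{and}\quad\varphi_{\gamma(j)}(\hat z_j(t))=-1.
\]
This defines a flow $(\phi_t)$ on $\T^3\times\{\pm1\}^3$ that preserves the uniform probability measure $\mathbf P$,
and $X_j(t)-X_j(0)=v_j\int_0^ts_j$.

The times at which $z_j(t)\in\{0,\frac12\}$ are spaced by $1/2v_j$. The first positive one depends only on $z_j$.
Let $x(j)\in\T^2$ be the value of $\hat z_j(t)$ at this time; it is uniformly distributed under $\mathbf P$.
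The following values are $x(j)+n\alpha(j)$, where $\alpha(j)=\hat v_j/2v_j$. Hence
\begin{equation}\label{position}
X_j(t)-X_j(0)=\tfrac12\,y_{2v_jt}\big(x(j),s_j(0)\big)+\mathcal O(1),
\end{equation}
where $y$ is the sum (\ref{yn}) with parameters $(\alpha(j),\gamma(j))$.
The maps $(v,\Gamma)\mapsto(\alpha(j),\gamma(j))$ are submersions. So, for almost every $(v,\Gamma)$, the results of Sections \ref{sec2} and \ref{sec4}
hold for these three pairs, and also after exchanging the two coordinates of $\T^2$.

\begin{Lemma}\label{independence}
For almost every $(v,\Gamma)$, the process $(X(Tt)-X(0))/\sqrt T$ converges under $\mathbf P$ to the limit in Proposition \ref{result2}.
\end{Lemma}
\emph{Proof.} By (\ref{position}) and Proposition \ref{result1}, each coordinate converges, and so the triple is tight.
We have to show that the coordinates are asymptotically independent. Fix times $t_1,\dots,t_r$, and Lipschitz functions $g_j:\R^r\rightarrow[-1,1]$. Put
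\[
G_j(z)=g_j\Big(\big(y_{2v_jTt_i}(x(j),1)/\sqrt T\big)_{i\le r}\Big).
\]
Averaging over the independent signs $s_j(0)$ replaces each $g_j$ by its even part, so we take the $g_j$ even.
Suppose that $g_3$ has mean zero under the limit law of its argument. We will show that
\begin{equation}\label{triple}
\int_{\T^3}G_1G_2G_3\dd z\rightarrow0\quad\text{as}\quad T\rightarrow\infty.
\end{equation}
This means that the third coordinate is asymptotically independent of the pair formed by the other two. Permuting the axes then gives the Lemma.

We use the following van der Corput argument twice. Let $\tau$ be a translation of $\T^3$, and let $G,H$ be real functions bounded by $1$, depending on $T$.
Say that $G$ is \emph{rigid} for $\tau$ if, for every $\epsilon>0$, infinitely many integers $q$ satisfy $\limsup_T\|G\circ\tau^q-G\|_{\mathrm L^2}\le\epsilon$. Then
\begin{equation}\label{vdc}
\text{$G$ rigid for $\tau$ and }\int H\cdot H\circ\tau^l\rightarrow0\text{ for all }l\ne0\quad\Longrightarrow\quad\int GH\rightarrow0.
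\end{equation}
Indeed, average the identity $\int GH=\int G\circ\tau^q\cdot H\circ\tau^q$ over $L$ such integers $q$.
The Cauchy-Schwarz inequality gives $\limsup_T|\int GH|\le\epsilon+L^{-1/2}$.

Let $\tau_1$ be the translation by $(0,v_2/v_1,0)$, and $\tau_2$ the translation by $(v_1/v_2,0,0)$.
For $j=1,2$, the map $\tau_j^q$ adds $(2q\alpha_1(j),0)$ to $x(j)$. By (\ref{cocycle}), this replaces $y_N^{0,0}$ by $y_N^{0,2q}$, up to a sign that
does not depend on $N$. Since $g_j$ is even and Lipschitz, Proposition \ref{moments} for $(\alpha(j),\gamma(j))$ gives
\[
\limsup_{T\rightarrow\infty}\|G_j\circ\tau_j^q-G_j\|^2_{\mathrm L^2}\le\C\,\big(R(0)-R(2q)\big).
\]
By Lemma \ref{kappa}, $G_j$ is thus rigid for $\tau_j$. Translations commute, so $G_2\cdot G_2\circ\tau_1^l$ is also rigid for $\tau_2$.
By (\ref{vdc}) for $\tau_1$, (\ref{triple}) holds if
\[
\int(G_2\cdot G_2\circ\tau_1^l)\,(G_3\cdot G_3\circ\tau_1^l)\dd z\rightarrow0\quad\text{for all }l\ne0.
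\]
By (\ref{vdc}) for $\tau_2$, this holds in turn if
\begin{equation}\label{box}
\int G_3\cdot G_3\circ\tau_1^l\cdot G_3\circ\tau_2^{l'}\cdot G_3\circ\tau_1^l\tau_2^{l'}\dd z\rightarrow0\quad\text{for all }l,l'\ne0.
\end{equation}
Now $\tau_2^{d'}\tau_1^{d''}$ adds $(d'v_1/v_2,\,d''v_2/v_1)$ to $x(3)$, and this is the vector $\delta_d$ of Section \ref{sec2} for $\alpha=\alpha(3)$.
Since $g_3$ is even, the signs $s_d$ play no role, and Lemma \ref{joint} shows that the four factors in (\ref{box}) are asymptotically independent.
Their means tend to $0$, so (\ref{box}) holds. $\square$

\begin{Lemma}\label{ergodic}
For almost every $(v,\Gamma)$, the flow $(\phi_t)$ is ergodic.
\end{Lemma}
\emph{Proof.} Fix $v$ with rationally independent components, such that the three angles $\alpha_1(j)$ are rich.
Suppose that ergodicity fails for a set of $\Gamma$ of positive measure.
Expand an invariant function in the characters of $\{\pm1\}^3$. Since the linear flow on $\T^3$ is ergodic, we find a non empty set $I\subset\{1,2,3\}$
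such that, for a set of $\Gamma$ of positive measure, there is an invariant function $u(z)\prod_{j\in I}s_j$ with $|u|=1$. Say that $3\in I$.

By Fubini's theorem, we can freeze all the parameters except $g=\gamma_1^1(3)$, in such a way that $u$ exists for a set of $g$ of positive measure.
Take two values $g,g'$ in this set, and let $w$ be the quotient of the corresponding functions $u$. Then
\[
w(z+tv)\,\Psi_t(z)=w(z),
\]
where $\Psi_t(z)$ is the product of the values of $\psi_{(g,g')}(z_1(t'))$ at the times $t'\in(0,t]$ with $z_3(t')\in\{0,\frac12\}$.
This does not depend on $z_2$. So a non zero Fourier coefficient $w_0(z_1,z_3)$ of $w$ with respect to $z_2$ satisfies the same equation,
up to a constant factor of modulus $1$ depending on $t$. In particular $|w_0|$ is constant.

For $t=q/v_3$, the point $(z_1,z_3)$ moves by $(2q\alpha_1(3),0)$, and $\Psi_t=F_{2q}[(g,g')](x_1(3))$.
Translations are continuous in $\mathrm L^2$, and so $|\int F_{2q}[(g,g')]\dd x|\rightarrow1$ when $|q\alpha_1(3)|_\T\rightarrow0$.
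This holds for a set of $(g,g')$ of positive measure, and contradicts point 2) of Lemma \ref{rigid} with $m=2$. $\square$

\medskip
\noindent\emph{Proof of Proposition \ref{result2}.}
We pass from $\mathbf P$ to other initial laws by Eagleson's argument \cite{eag}.
The given initial law induces a density $f\in\mathrm L^1(\mathbf P)$.
Let $G_T$ be a fixed bounded Lipschitz function of the path $(X(Tt)-X(0))/\sqrt T$.
The speed is bounded, so $G_T\circ\phi_u-G_T\rightarrow0$ uniformly, for $u$ in any bounded interval. Hence, for every $L>0$,
\[
\int G_Tf\dd\mathbf P-\int G_Tf_L\dd\mathbf P\rightarrow0,\qquad\text{where}\quad f_L=\frac1L\int_0^Lf\circ\phi_u\dd u.
\]
By Lemma \ref{ergodic}, $f_L\rightarrow1$ in $\mathrm L^1$ as $L\rightarrow\infty$. So the limit is the one in Lemma \ref{independence}.
Finally, $X(0)/\sqrt T\rightarrow0$. $\square$

\medskip
\noindent\emph{Proof of Corollary \ref{result3}.}
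In 1), the density $f$ is bounded. By (\ref{position}) and point 2) of Proposition \ref{moments}, the variables $|X(t)-X(0)|^2/t$ are then bounded in $\mathrm L^2$.
So they are uniformly integrable, and 1) follows from Proposition \ref{result2}.
The set of velocities for which Proposition \ref{result2} holds is invariant under dilations, and thus has full measure in $\mathbf S^2$.
We obtain 2) by conditioning on $v$ and using dominated convergence. $\square$

\end{document}
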